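# An optimal multiplicity estimate for Hilbert quasimodular forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** For any totally real field, a nonzero Hilbert quasimodular form of weight $w$ and depth at most $l$ is shown to vanish at a cusp to order at most $\kappa w(l+1)$, where $\kappa$ depends only on the group. This is best possible up to the value of $\kappa$. The bound is deduced from an inequality for the contact of algebraic curves with a solution of a polynomial differential system, which is uniform over finite covers of projective space.

The inequality does not involve modular forms. It also extends Nesterenko's multiplicity estimate to systems in several independent variables, with the optimal exponent, at every nonsingular point lying on no atypical subvariety.

## Introduction

A multiplicity estimate bounds the order of vanishing of a polynomial in given functions in terms of its degree. For functions of one variable satisfying a polynomial differential system, Nesterenko [13] obtained, at nonsingular points, an estimate which agrees up to a constant with the lower bound given by counting parameters. His analogous estimate at the cusp for the Eisenstein series $E_2,E_4,E_6$ underlies his theorem on their values [14]. It is a long-standing problem to do the same for modular forms in several variables. The differential algebra was developed by Bertrand and Zudilin [3] for Siegel forms and by Pellarin [15] for Hilbert forms; see Fonseca's survey [7] for the program as a whole. Binyamini [4, Section 6] has raised the general problem of multiplicity estimates for foliations defined by several vector fields. Optimal estimates in several variables are available on commutative algebraic groups, by work of Philippon [17]. The bounds of Gabrielov and Khovanskii [8] apply to general systems, but have larger exponents.

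Our main concern is the problem for Hilbert quasimodular forms. Let $F$ be a totally real field of degree $g\ge2$, and $\Gamma\subset SL_2(F)$ a group commensurable with $SL_2(\mathcal O_F)$. A quasimodular form for $\Gamma$ has an expansion $\phi=\sum a_\nu e^{2\pi i\operatorname{Tr}(\nu\tau)}$, and its *order* is the least value of $\operatorname{Tr}\nu$ with $a_\nu\neq0$. The forms of weight $w$ and depth at most $l$ make up a space of dimension roughly $w^g(l+1)^g$, while vanishing to order $T$ imposes roughly $T^g$ conditions. We prove the bound that this count predicts:
$$\operatorname{ord}\phi\le\kappa\,w\,(l+1).$$
For $l=0$, this is the classical estimate of Sturm type. In one variable, such a bound follows from a resultant or a Wronskian (e.g., [16, Section 2]). In $g$ variables, a resultant produces a modular form whose weight is of order $wl^g$, and we know of no earlier bound of the right order for any $g\geq2$. The estimate in [14] also allows the exponential variable $q$ as an argument. We do not treat that extension; see Question 4.5.

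The proof shows that no algebraic curve has excessive contact with the graph of the quasimodular forms, and then uses intersection theory to pass from curves to hypersurfaces. The main obstacle is that infinitely many special subvarieties pass through the cusp. We work on the smallest one containing a given curve, so all constants must be independent of that subvariety. This is arranged in Sections 1 and 2. Section 3 gives the passage to hypersurfaces and the estimate at nonsingular points, and Section 4 specializes to Hilbert modular varieties.

Several ingredients are borrowed. Comparing the terms in a chain of zero sets is standard in zero estimates [17], and Jacobian determinants are used to bound multiplicities in [8]. Lemma 1.2 is a uniform statement in the spirit of Chardin and Philippon [6]. Lemma 4.2 is a form of the Ax–Schanuel theorem of Blázquez-Sanz, Casale, Freitag and Nagloo [5].

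> *All varieties and all algebraic functions below are defined over $\mathbb C$.*

## 1. Finite covers of projective space

**Definitions.** Let $V$ be a normal irreducible projective variety of dimension $r\ge1$, and $\pi:V\to\mathbb P^r$ a finite morphism. Set $H=\pi^*\mathcal O(1)$. Let $G$ be the section of $H$ given by the hyperplane at infinity, and $z_1,\dots,z_r$ the affine coordinates. Let $R$ be the coordinate ring of $\{G\neq0\}$, filtered by the subspaces $R_L=G^{-L}H^0(V,LH)$. For $m\ge1$, set $A=R[y_1,\dots,y_m]$, and let $A_{L,d}$ consist of the polynomials of degree at most $d$ with coefficients in $R_L$.

Let $c$ be a positive integer. A *system of level $c$* on $V$ consists of a nonzero $\Delta\in R$ and derivations $D_1,\dots,D_r$ of $A$ such that

1. $D_j$ extends the derivation $\partial_j=\Delta\,\partial/\partial z_j$;
2. $G^c\partial_j$ is a regular section of $T_V\otimes H^c$ on the smooth locus of $V$;
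3. $D_jy_i\in A_{c,c}$ for all $i,j$.

By normality, $\partial_jR_L\subseteq R_{L+c+1}$, and so $D_jA_{L,d}\subseteq A_{L+c+1,d+c}$. Let $V^\circ$ be the open set where $G\neq0$, $\Delta\neq0$ and $\pi$ is étale, and put $W=V^\circ\times\mathbb A^m$. The $D_j$ span a subbundle $\mathcal F\subset T_W$ of rank $r$.

Fix such a system. In Sections 1 and 2, a constant is called *bounded* if it depends only on $r$, $m$ and $c$. In particular, it may not depend on the degree of $\pi$.

Choose a resolution $\rho:\widetilde V\to V$ which is an isomorphism over the smooth locus. Let $M_L$ be the space of functions obtained by contracting $\eta/G^L$ with $\partial_1\wedge\dots\wedge\partial_r$, for $\eta\in H^0(\widetilde V,K_{\widetilde V}+LH)$. Then $M_L\subseteq R_{L+rc}$ and $R_aM_L\subseteq M_{L+a}$, so that $M=\bigcup_LM_L$ is an ideal of $R$.

**Lemma 1.1.** *The elements of $M_{r+1}$ have no common zero on $V^\circ$, and $M_{r+1+L}=\mathbb C[z]_{\le L}M_{r+1}$ for all $L\ge0$.*

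*Proof.* The Grauert–Riemenschneider and Kawamata–Viehweg theorems give $H^i(V,\rho_*K_{\widetilde V}\otimes H^j)=0$ for $i,j\ge1$. Hence the sheaf $\pi_*\rho_*K_{\widetilde V}$ on $\mathbb P^r$ is $(r+1)$-regular. Both statements follow from Mumford's theorem [11, Theorem 1.8.3] and the finiteness of $\pi$. ∎

**Lemma 1.2.** *There is a bounded integer $c_1$ with the following property. If $L,d\ge1$ and $Y$ is an irreducible component of the zero set in $W$ of a subspace of $A_{L,d}$, then the ideal of $Y$ is generated at the generic point of $Y$ by elements of $A_{c_1L,c_1d}$.*

*Proof.* We may assume that $Y\ne W$. Put $n=r+m$ and $\widetilde W=\widetilde V\times\mathbb P^m$. The given polynomials are sections of $\mathcal A=H^L\boxtimes\mathcal O(d)$. Let $\mathfrak a$ be their base ideal, and $\lambda\le n$ its log canonical threshold at the generic point of $Y$.

Localize at that point. There, $\mathfrak a$ is primary to the maximal ideal. On a log resolution, membership in the multiplier ideal $\mathcal J=\mathcal J(\mathfrak a^\lambda)$ requires vanishing to order at most one along each divisor, and it requires vanishing along at least one divisor. Hence $\mathcal J$ equals the maximal ideal.

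Put $\mathcal B=H\boxtimes\mathcal O(1)$. By Nadel's theorem [11, Section 9.4], the sheaves
$$K_{\widetilde W}\otimes\mathcal A^{n+1}\otimes\mathcal B^j\otimes\mathcal J\qquad(j\ge0)$$
have no higher cohomology. Taking $j$ large, we see that their higher direct images on $V\times\mathbb P^m$ vanish. On this variety $\mathcal B$ is ample and globally generated, so the direct image for $j=n$ is globally generated [11, Theorem 1.8.5]. Contract its sections with $\partial_1\wedge\dots\wedge\partial_r\wedge\partial_{y_1}\wedge\dots\wedge\partial_{y_m}$, which has no zero on $W$. This gives the required polynomials. ∎

Now let $B\subset V$ be an irreducible curve meeting $V^\circ$, with ideal $\mathfrak p\subset R$. Write $\mathfrak p^{(t)}$ for the symbolic powers of $\mathfrak p$, and set
$$h(L,t)=\dim M_L/(M_L\cap\mathfrak p^{(t)})\qquad(t\ge1).$$
By Lemma 1.1, $h(L,t)>0$ when $L\ge r+1$. We need two doubling properties of this function which are independent of $B$.

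**Lemma 1.3.** (a) *If $s,L,T$ are positive integers with $T\le sL$, then $h(r+1+T,t)\le s^r\,h(r+1+L,t)$.*

(b) *There is a bounded integer $c_2$ such that $h(L,2t)\le2^{r-1}h(L+c_2t,t)$ for all $L,t\geq1$.*

*Proof.* (a) By Lemma 1.1, $M/(M\cap\mathfrak p^{(t)})$ is a quotient of the free $\mathbb C[z]$-module on a basis of $M_{r+1}$. Choose a monomial order on this module which refines the degree. Then $h(r+1+L,t)$ is the number of standard monomials $z^\alpha e$ of degree at most $L$. The map $z^\alpha e\mapsto z^{\lfloor\alpha/s\rfloor}e$ preserves standard monomials, and its fibres have at most $s^r$ elements.

(b) Choose a smooth point $b$ of $B\cap V^\circ$, and local coordinates $u_1,\dots,u_{r-1},v$ at $b$ with $B=\{u=0\}$. Order the monomials $u^\alpha v^k$ first by $|\alpha|$, then by $k$, and then lexicographically in $\alpha$. Call the smallest monomial of a nonzero function its *initial monomial*. Then $h(L,t)$ counts the initial monomials of elements of $M_L$ which have $|\alpha|<t$.

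Choose constant linear combinations $\delta_i$ of the $\partial_j$ which equal $\partial/\partial u_i$ at $b$. The operator $\partial/\partial u_i$ changes the pair $(|\alpha|,k)$ by $(-1,0)$. Every other term of $\delta_i$ changes it by a lexicographically larger amount. Hence, if $\varphi$ has initial monomial $u^\alpha v^k$ and $\beta\le\alpha$, then $\delta^\beta\varphi$ has initial monomial $u^{\alpha-\beta}v^k$.

Take $\varphi\in M_L$ with $|\alpha|<2t$, and $\beta=\lceil\alpha/2\rceil$. Choose $\mu\in M_{r+1}$ with $\mu(b)\ne0$. Then $\mu\delta^\beta\varphi$ lies in $M_{L+c_2t}$, where $c_2=rc+2c+r+3$. Its initial monomial is $u^{\lfloor\alpha/2\rfloor}v^k$, whose degree in $u$ is less than $t$. The resulting map on initial monomials is at most $2^{r-1}$ to one. ∎

## 2. Contact with curves

**Definitions.** Let $\Sigma$ be a finite subset of $\pi^{-1}(0)$, and $\widehat R=\prod_{\sigma\in\Sigma}\widehat{\mathcal O}_{V,\sigma}$. The points of $\Sigma$ need not lie in $V^\circ$, and they may be singular on $V$. A *solution* is a tuple $f\in\widehat R^m$ such that $\partial_jf_i=(D_jy_i)(f)$ for all $i,j$. It follows that $(D_jP)(f)=\partial_j(P(f))$ for all $P\in A$.

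A *curve* will mean a morphism from a smooth connected projective curve $C$ to $V\times\mathbb P^m$, whose image meets $W$ and projects onto a curve $B\subset V$. Write $\deg_{L,d}C$ for the degree of $H^L\boxtimes\mathcal O(d)$ on $C$. An element of $A_{L,d}$ which is not identically zero on $C$ has at most $\deg_{L,d}C$ zeros, counted with multiplicity, over $\{G\ne0\}\times\mathbb A^m$.

For a point $p\in C$ mapping to some $(\sigma,f(\sigma))$ with $\sigma\in\Sigma$, set
$$a_p=\min_j\operatorname{ord}_pz_j,\qquad b_p=\min_i\operatorname{ord}_p(y_i-f_i).$$
The *contact* of $C$ with $f$, truncated at a positive integer $T$, is
$$\operatorname{con}_T(C)=\sum_p\min(Ta_p,b_p).$$

An irreducible closed subvariety $Y\subseteq W$ is *typical* if, at a general point $p\in Y$, either $T_pY\cap\mathcal F_p=0$ or $T_pY+\mathcal F_p=T_pW$. Otherwise it is *atypical*.

We first construct an auxiliary polynomial. It is required to be small only on a thickening of $B$, and this allows us to keep its multiplicity over $B$ under control. Below, $D^\alpha$ denotes a word of length $|\alpha|$ in the $D_j$.

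**Proposition 2.1.** *There is a bounded integer $c_3$ with the following property. Let $f$ be a solution, $B$ an irreducible curve in $V$ meeting $V^\circ$, and $L,d,T$ positive integers with $d\le L$ and $T\le Ld^{m/r}$. Then there exist $P\in A_{c_3L,c_3d}$ and a positive integer $t\le c_3d$ such that*

(a) *$P$ has multiplicity less than $2t$ at every point of $W$ over a general point of $B$;*

(b) *$(D^\alpha P)(f)\in(z)^T\widehat R+\mathfrak p\widehat R$ whenever $|\alpha|<2t$.*

*Proof.* Choose a bounded integer $e$ with $e^m>8^rm!$, and set
$$t=ed,\qquad T'=T+2t,\qquad L'=r+1+eL+c_2t.$$
Choose $\tilde f_i\in R$ congruent to $f_i$ modulo $(z)^{T'}\widehat R$. We look for a polynomial $P$ of degree at most $t$, with coefficients in $M_{L'}$, such that
$$P(\tilde f)\in(z)^{T'}R+\mathfrak p^{(2t)}.\tag{2.1}$$

The element $P(\tilde f)$ lies in $M$, and $M=M_{r+1+T'}+(z)^{T'}M$ by Lemma 1.1. Thus (2.1) imposes at most $h(r+1+T',2t)$ linear conditions. We have $T'\le s\,eL$ for the integer $s=\lceil d^{m/r}\rceil+2\le4d^{m/r}$. By Lemma 1.3, the number of conditions is at most
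$$s^r2^{r-1}h(L',t)\le8^rd^m\,h(L',t).$$
On the other hand, the polynomials with all coefficients in $\mathfrak p^{(t)}$ form a subspace of codimension $\binom{t+m}{m}h(L',t)$, which is larger. Hence some $P$ satisfies (2.1) and has a coefficient outside $\mathfrak p^{(t)}$. Since $d\le L$, its degrees are as required.

Expand $P$ in local coordinates at a general point of $B$. Some monomial of degree less than $t$ has as its coefficient a nonzero polynomial in $y$ of degree at most $t$. This gives (a).

Each $\partial_j$ maps $(z)^k$ into $(z)^{k-1}$ and $\mathfrak p^{(k)}$ into $\mathfrak p^{(k-1)}$. Therefore (b) follows from (2.1). ∎

**Theorem 2.2.** *There is a bounded integer $c_*$ with the following property. Let $f$ be a solution, and let $C$ be a curve whose image lies in no atypical subvariety. Then*
$$\operatorname{con}_T(C)\le c_*\deg_{L,d}C$$
*for all positive integers $L,d,T$ with $d\le L$ and $T\le Ld^{m/r}$.*

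*Proof.* Take $P$ and $t$ from Proposition 2.1. There is a bounded $c_4$ such that $D^\alpha P\in A_{c_4L,c_4d}$ for $|\alpha|<2t$. Define
$$e_0=c_4,\qquad e_{i+1}=r(c_1e_i+c+1)+1.$$
Let $Z_i\subseteq W$ be the zero set of all elements of $A_{e_iL,e_id}$ which vanish on $C$. Let $n_i$ be the largest dimension of a component of $Z_i$ containing the image of $C$ in $W$. The $n_i$ are nonincreasing and lie between $1$ and $r+m$, so $n_i=n_{i+1}$ for some $i<r+m$. Choose a component $Y$ of $Z_{i+1}$ of this dimension which contains the image of $C$. Then $Y$ is also a component of $Z_i$. Moreover:

(∗) An element of $A_{e_{i+1}L,e_{i+1}d}$ which does not vanish on $Y$ does not vanish on $C$.

It therefore suffices to find $Q\in A_{e_{i+1}L,e_{i+1}d}$, not vanishing on $C$, such that
$$\operatorname{ord}_pQ\ge\min(Ta_p,b_p)\tag{2.2}$$
at each point $p$ occurring in $\operatorname{con}_T(C)$. By hypothesis $Y$ is typical, and there are two cases.

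Suppose first that $TY+\mathcal F=TW$ generically along $Y$. By Proposition 2.1(a) and semicontinuity, $P$ has multiplicity less than $2t$ along $Y$. The $D_j$ span the normal space of $Y$ at a general point. Hence some $Q=D^\alpha P$ with $|\alpha|<2t$ does not vanish on $Y$, nor, by (∗), on $C$. At $p$, the function $Q(y)-Q(f)$ has order at least $b_p$. The function $Q(f)$ has order at least $Ta_p$, by Proposition 2.1(b), because $\mathfrak p$ vanishes on $C$. This proves (2.2).

Now suppose that $TY\cap\mathcal F=0$ generically along $Y$. By Lemma 1.2, there are $E_1,\dots,E_r\in A_{c_1e_iL,c_1e_id}$, vanishing on $Y$, such that $J=\det(D_jE_k)$ does not vanish on $Y$. By (∗), $J$ does not vanish on $C$. Choose $j_0$ such that $z_{j_0}$ is not constant on $C$, and set $Q=z_{j_0}J$.

Let a dot denote differentiation with respect to a local parameter at $p$, and put
$$w_k=\Delta\dot y_k-\sum_j\dot z_j\,D_jy_k.$$
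For every $E\in A$, we have along $C$ the identity
$$\Delta\dot E=\sum_j\dot z_j\,D_jE+\sum_kw_k\frac{\partial E}{\partial y_k},$$
since both sides are derivations in $E$ which agree on $R$ and on the $y_k$. Because $f$ is a solution,
$$w_k=\Delta(\dot y_k-\dot f_k)-\sum_j\dot z_j\bigl[(D_jy_k)(y)-(D_jy_k)(f)\bigr],$$
and so $\operatorname{ord}_pw_k\ge b_p-1$.

The $E_k$ vanish on $C$, whence $\sum_j\dot z_jD_jE_k$ has order at least $b_p-1$ for each $k$. By Cramer's rule, the same holds for $\dot z_{j_0}J$. Since $z_{j_0}(p)=0$, we conclude that $\operatorname{ord}_pQ\ge b_p$. This proves (2.2), and we may take $c_*=e_{r+m}$. ∎

## 3. Multiplicity estimates

**Definitions.** Let $S$ be an irreducible projective variety of dimension $k\geq1$ with an ample line bundle $H$. Let $s\in S$, and let $\mathfrak m$ be the maximal ideal of the analytic local ring at $s$. For a germ $\varphi$, write $\operatorname{ord}_{\mathfrak m}\varphi$ for the supremum of the integers $T$ with $\varphi\in\mathfrak m^T$.

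Let $X\subseteq S\times\mathbb P^N$ be an irreducible closed subvariety of dimension $n=k+m$. Let $f:(S,s)\to\mathbb A^N$ be a holomorphic germ whose graph lies in $X$, and put $x=(s,f(s))$. The elements $y_i-f_i$, together with $\mathfrak m^T$, generate an ideal $\mathfrak b_T$ on $X$ which is primary to the maximal ideal of $x$. In particular, $\mathfrak b_T$ is algebraic. For a nonconstant morphism from a smooth connected projective curve $C$ to $X$, let $\mathfrak b_T\cdot C$ denote the degree of the divisor cut out by $\mathfrak b_T$.

**Proposition 3.1.** *Suppose there is a positive integer $c_*$ such that*
$$\mathfrak b_T\cdot C\le c_*\deg_{L,d}C\tag{3.1}$$
*whenever $1\le d\le L$, $T\le Ld^{m/k}$, and $C\to S$ is nonconstant. Then there is a constant $\kappa$ such that*
$$\operatorname{ord}_{\mathfrak m}P(f)\le\kappa Ld^{m/k}$$
*for all $1\le d\le L$ and every section $P$ of $H^L\boxtimes\mathcal O(d)$ which does not vanish on $X$.*

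*Proof.* Inequality (3.1) also holds for curves lying over $s$. Indeed, on such a curve, $\mathfrak b_T$ contains a linear form in $y$ which is not identically zero.

Suppose that $P(f)\in\mathfrak m^T$, so that $P\in\mathfrak b_T$. Let $K$ be the least positive integer with
$$T\le K^{n/k}Ld^{m/k}=(KL)(Kd)^{m/k}.$$
We must bound $K$.

Blow up $\mathfrak b_T$. Let $\mathcal E$ be the exceptional Cartier divisor, and $\mathcal A$ the pullback of $H^L\boxtimes\mathcal O(d)$. The class $\mathcal A-\mathcal E$ is effective. The class $c_*K\mathcal A-\mathcal E$ is nef, by (3.1) applied to $(KL,Kd)$ and the relative ampleness of $-\mathcal E$. Since $\mathcal E$ lies over a point,
$$0\le(\mathcal A-\mathcal E)(c_*K\mathcal A-\mathcal E)^{n-1}=(c_*K)^{n-1}\mathcal A^n-e(\mathfrak b_T),$$
where $e$ denotes the Hilbert–Samuel multiplicity. Also, $\mathcal A^n=O(L^kd^m)$, because $\dim S=k$ and $d\le L$. Thus
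$$e(\mathfrak b_T)=O(K^{n-1}L^kd^m).\tag{3.2}$$

For a lower bound, fix a system of parameters $z_1,\dots,z_k$ at $s$, and an integer $a$ with $\mathfrak m^a\subseteq(z)$. We may assume that $t=\lfloor T/ak\rfloor\ge1$. Then $\mathfrak b_T$ is contained in the ideal $\mathfrak q$ generated by the $y_i-f_i$ and the $z_j^t$.

A choice of $n$ general linear combinations of these generators defines a finite map $(X,x)\to(\mathbb C^n,0)$ of degree $e(\mathfrak q)$. On the graph of $f$, this map factors through $(z_1^t,\dots,z_k^t)$. It therefore has fibres with at least $t^k$ points arbitrarily close to $x$. Consequently,
$$e(\mathfrak b_T)\ge e(\mathfrak q)\ge t^k\ge(T/2ak)^k.$$

If $K\ge2$, then $T^k>(K/2)^nL^kd^m$. Comparison with (3.2) gives $K^n=O(K^{n-1})$, as desired. ∎

**Theorem 3.2.** *Consider a system as in Section 1, a point $s\in V^\circ$ with $\pi(s)=0$, and a holomorphic solution $f$ near $s$. Assume that no atypical subvariety passes through $(s,f(s))$. Then there is a constant $\kappa$ such that*
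$$\operatorname{ord}_sP(f)\le\kappa Ld^{m/r}$$
*for all $1\le d\le L$ and all nonzero $P\in A_{L,d}$.*

*Proof.* Apply Proposition 3.1 to $X=V\times\mathbb P^m$. Its hypothesis is supplied by Theorem 2.2, with $\Sigma=\{s\}$. ∎

Counting parameters shows that the exponent cannot be lowered. For $r=1$, the atypical subvarieties are the proper invariant ones, and we recover the estimate of [13] for $L\ge d$. For $r\geq2$, algebraic independence of the $f_i$ is not enough. For instance, if $f_i=e^{\lambda_iz_1}$ with the $\lambda_i$ linearly independent over $\mathbb Q$, then orders comparable to $Ld^m$ occur.

## 4. The Hilbert modular case

**Definitions.** Let $F$, $g$ and $\Gamma$ be as in the Introduction. For $\gamma\in\Gamma$, let $(c_i,d_i)$ be the bottom row of $\gamma$ under the $i$-th real embedding, and put $j_i=c_i\tau_i+d_i$. The group $\Gamma$ acts on $\mathbb H^g\times\mathbb C^g$ by
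$$\gamma(\tau,\xi)=\bigl(\gamma\tau,\ (j_i^2\xi_i+c_ij_i)_i\bigr).$$
A *quasimodular form of weight $w$ and depth at most $l$* is a function $\phi(\tau)=\Phi(\tau,0)$, where $\Phi$ is holomorphic, is a polynomial of degree at most $l$ in each $\xi_i$, and satisfies
$$\Phi(\gamma(\tau,\xi))=\Bigl(\prod_ij_i\Bigr)^w\Phi(\tau,\xi).$$
By the Götzky–Koecher argument, the Fourier expansion of $\phi$ involves only $\nu=0$ and totally positive $\nu$. Since $\Gamma$ may be replaced by a conjugate, it is enough to treat the cusp $\infty$. After passing to a subgroup of finite index, we also assume that $\Gamma$ is neat.

We use the standard facts on Hilbert modular varieties and their compactifications from [2] and [9]. Put $S=\Gamma\backslash\mathbb H^g$, and let $S^*$ be its normal projective Baily–Borel compactification, obtained by adding finitely many cusps. Choose $k_0$ so that:

- the modular forms of weight $k_0L$ are the sections of $LH$, for a very ample line bundle $H$ on $S^*$;
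- some form $G$ of weight $k_0$ vanishes at every cusp except $\infty$, and $G(\infty)\neq0$.

Set $U=S\cap\{G\ne0\}$.

The tangent bundle of $S$ is a sum of line bundles $T_j$, spanned locally by the $\partial/\partial\tau_j$. For each $j$, choose finitely many sections of $T_j$ over $U$ with no common zero. They have the form
$$\theta=\varphi_\theta\,G^{-b}\,\partial/\partial\tau_j$$
for a common $b$. Here $\varphi_\theta$ is a holomorphic modular form, of weight $bk_0-2$ in $\tau_j$ and weight $bk_0$ in the other variables. The functions
$$y_\theta=\varphi_\theta\,G^{-b}\Bigl(G^{-1}\frac{\partial G}{\partial\tau_j}-k_0\xi_j\Bigr)$$
are $\Gamma$-invariant. They identify the part of $\Gamma\backslash(\mathbb H^g\times\mathbb C^g)$ over $U$ with an algebraic subbundle of rank $g$ in $U\times\mathbb A^N$. Let $X\subseteq S^*\times\mathbb P^N$ be its closure, so that $\dim X=2g$.

Setting $\xi=0$ gives functions $f_\theta=\theta(G)/G$, which are holomorphic at $\infty$ by the Koecher principle. We are thus in the setting of Section 3, with $s=\infty$ and $k=m=g$.

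The vector fields $\partial/\partial\tau_j+\xi_j^2\,\partial/\partial\xi_j$ define a $\Gamma$-invariant foliation. Its leaves are given by $\xi_j=1/(\lambda_j-\tau_j)$ for $\lambda\in(\mathbb P^1)^g$, and $\Gamma$ acts on $\lambda$ by Möbius transformations. Thus we have an open subset of a flat $(\mathbb P^1)^g$-bundle, in which $\xi=0$ is a leaf.

We shall need two facts about monodromy. The first is the usual description of special subvarieties (cf. [12]).

**Lemma 4.1.** *There is a countable family of finite morphisms $S'\to S$, including the identity, with the following properties.*

(a) *Each $S'$ is an arithmetic quotient of a submanifold*
$$\mathcal D=\{\tau\in\mathbb H^g\mid\tau_i=\gamma_i\tau_{j(i)}\text{ for }i\notin J\}\cong\mathbb H^J.$$
*Here $J$ is a nonempty subset of $\{1,\dots,g\}$, $j(i)\in J$, and $\gamma_i\in PGL_2(\mathbb R)^+$.*

(b) *Let $Z\subseteq S'$ be an irreducible subvariety of positive dimension. Suppose that some point of $Z$ maps outside the images of all members of the family of dimension less than $\dim S'$. Then the monodromy of the smooth locus of $Z$ is Zariski dense in $PGL_2^J$.*

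*Proof.* Let $Z\subseteq S$ be irreducible of positive dimension, and choose a lift of its smooth locus to $\mathbb H^g$. Let $\mathbf M$ be the identity component of the Zariski closure of its monodromy in $\operatorname{Res}_{F/\mathbb Q}SL_2$. By the theorem of Deligne and André [1], $\mathbf M$ is a semisimple $\mathbb Q$-group, normal in the generic Mumford–Tate group of $Z$. In particular, it is normalized by the Hodge homomorphism $h_\tau$ for each $\tau$ in the lift.

The group $\mathbf M$ is nontrivial, since bounded holomorphic functions on an irreducible algebraic variety are constant. Being defined over $\mathbb Q$, it projects onto each of the $g$ factors $SL_2$. By Goursat's lemma, its image in $PGL_2^g$ is a copy of some $PGL_2^J$, in which the $i$-th coordinate is the conjugate of the $j(i)$-th by some $\gamma_i\in PGL_2(\mathbb R)$. The condition that $h_\tau$ normalize $\mathbf M$ now reads $\tau_i=\gamma_i\tau_{j(i)}$.

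Hence the lift lies in a submanifold $\mathcal D$ as in (a), determined by $\mathbf M$. The quotient $(\Gamma\cap\mathbf M)\backslash\mathcal D$ is a Shimura variety, finite over $S$. Take these quotients as the family. It is countable because $\mathbf M$ is defined over $\mathbb Q$.

In the situation of (b), the group attached to the image of $Z$ lies in the group attached to $S'$. By hypothesis, it has at least as many simple factors. The two groups are therefore equal. ∎

The second fact is a case of [5, Theorem A]. We include the short argument, which follows that paper.

**Lemma 4.2.** *Let $\mathcal P\to Z$ be a principal bundle under a connected semisimple group $\mathbf G$, over a smooth irreducible variety, with a flat algebraic connection having Zariski dense monodromy. Let $\Lambda$ be a horizontal holomorphic arc in $\mathcal P$ whose projection is Zariski dense in $Z$, and let $Y$ be the Zariski closure of $\Lambda$. Then the connection form $\omega$ maps $T_qY$ onto $\mathfrak g=\operatorname{Lie}\mathbf G$ for general $q\in Y$.*

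*Proof.* Work on the smooth open subset of $Y$ where $\mathfrak h_q=\omega(T_qY)$ has maximal dimension. Since $d\omega=-\frac12[\omega,\omega]$, the flow of a vector field on $Y$ annihilated by $\omega$ preserves $\omega|_Y$. Thus $\mathfrak h_q$ is constant along $\Lambda$, and hence, by density, equal to a fixed subspace $\mathfrak h$. The same structure equation shows that $\mathfrak h$ is a subalgebra.

If $\mathfrak h\ne\mathfrak g$, it lies in a maximal proper subalgebra. The latter is either an ideal or its own normalizer, so it is the Lie algebra of a proper algebraic subgroup $\mathbf G'$. The image of $Y$ in $\mathcal P/\mathbf G'$ is then horizontal and dominates $Z$. Hence the monodromy has a finite orbit in $\mathbf G/\mathbf G'$, contradicting its density. ∎

**Proposition 4.3.** *The hypothesis of Proposition 3.1 holds for $X$. That is, there is an integer $c_*$ such that $\mathfrak b_T\cdot C\le c_*\deg_{L,d}C$ whenever $1\le d\le L$, $T\le Ld$, and $C\to S^*$ is nonconstant.*

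*Proof.* We may assume that $C$ passes through $x$. Its image $B_0$ in $S^*$ then meets $U$. Among the members of the family in Lemma 4.1 whose images contain $B_0\cap S$, choose $S'$ of least dimension, say $r=|J|$. Let $V$ be the normal projective completion of $S'$ which is finite over $S^*$. Replacing $C$ by a finite cover multiplies both sides of the desired inequality by the same number. We may therefore assume that $C$ maps to $V$, with image $B$.

We first construct a system on $V$ whose level is independent of $C$ and $S'$. For each $j$, choose one of our sections $\theta_j$ of $T_j$ which does not vanish on $B_0$, and write $y_j=y_{\theta_j}$. There are only finitely many possible choices. The product $\Pi=\prod_{j=1}^g\varphi_{\theta_j}$ has parallel weight. Let $\Pi_0$ be the quotient of $\Pi^{k_0}$ by the power of $G$ of the same weight. Along the leaves,
$$dy_j=\eta_{j0}+\eta_{j1}y_j+\eta_{j2}y_j^2,\tag{4.1}$$
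where the $\eta_{ji}$ are meromorphic $1$-forms on $S$ with poles only along $\Pi G=0$. Thus, for fixed integers $a$ and $e$, the forms $G^e\Pi_0^a\eta_{ji}$ are holomorphic sections of $\Omega^1_S\otimes H^e$.

The projection $T_{S'}\to\bigoplus_{j\in J}T_j$ is an isomorphism. For $j\in J$, let $\theta_j'$ be the vector field on $S'$ corresponding to $\theta_j$. We claim that $G^b\theta'_j$ is a regular section of $T_V\otimes H^b$ on the smooth locus of $V$, and that its pairings with the forms $G^e\Pi_0^a\eta$ are regular on $V$.

Both statements are clear on $S'$. When $r\ge2$, they follow on $V$ because $V\setminus S'$ is finite. When $r=1$, move a given cusp of $V$ to $\infty$, and let $q$ be the usual parameter there. The $\tau_i$ are then affine functions of $\tau_j$ on $\mathcal D$. The fields above are bounded multiples of $q\,\partial/\partial q$, and the forms are bounded multiples of $dq/q$, by the Koecher principle on $S$. This proves the claim.

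Choose $r$ general sections of $H$ on $S^*$ vanishing at $\infty$, and let $z_1,\dots,z_r$ be their quotients by $G$. They define a finite map $\pi:V\to\mathbb P^r$, étale at a general point of $B$. Put
$$\Delta=\Pi_0^a\det(\theta'_jz_i).$$
This function does not vanish on $B$. By Cramer's rule, $\Delta\,\partial/\partial z_i$ is a combination of the $\Pi_0^a\theta_j'$ with coefficients in $R_{(r-1)(b+2)}$. Consequently, equations (4.1) for $j\in J$ define a system on $V$ with $m=r$ unknowns. Its level is at most a constant determined by our initial choices on $S$.

Let $\Sigma\subset V$ be the preimage of $\infty$. The functions $f_{\theta_j}$, for $j\in J$, give a solution. The coordinates $y_j$ map $C$ to $V\times\mathbb P^r$. This does not increase $\deg_{L,d}C$, and
$$\mathfrak b_T\cdot C\le\operatorname{con}_T(C),$$
since the $z_i$ lie in $\mathfrak m$. By Theorem 2.2, it remains to show that every irreducible $Y\subseteq W$ containing the image of $C$ is typical.

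Suppose that $TY\cap\mathcal F\ne0$ generically. The members of the family of dimension less than $r$ are countable in number, and none of their images contains $B_0\cap S$. We can therefore choose a smooth point $p\in Y$ which lies over none of them, and near which $TY\cap\mathcal F$ is a nonzero subbundle. Integrating a section of this subbundle, we obtain a horizontal arc $\Lambda\subset Y$ through $p$. Let $Z\subseteq S'$ be the Zariski closure of its projection. By Lemma 4.1(b), the monodromy of $Z$ is Zariski dense in $PGL_2^J$.

Over the smooth locus of $Z\cap V^\circ$, let $\mathcal P$ be the flat $PGL_2^J$-bundle of triples of distinct points in each of the $r$ projective line bundles. Taking the first point of each triple gives a horizontal submersion onto the product of these bundles. Lift a subarc of $\Lambda$ horizontally to $\mathcal P$, and apply Lemma 4.2. We find points $q\in\Lambda$, smooth on $Y$, at which $T_qY+\mathcal F_q$ contains all vertical vectors, and so equals $T_qW$. This is an open condition on the smooth locus of $Y$. Therefore $Y$ is typical. ∎

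We can now prove our main theorem.

**Theorem 4.4.** *Let $F$ be a totally real field of degree $g\ge2$, and $\Gamma\subset SL_2(F)$ a group commensurable with $SL_2(\mathcal O_F)$.*

(a) *There is a constant $\kappa$ such that every nonzero quasimodular form $\phi$ for $\Gamma$, of weight $w\ge1$ and depth at most $l$, where $0\le l\le w$, satisfies*
$$\operatorname{ord}\phi\le\kappa\,w\,(l+1).$$

(b) *There is a constant $\varepsilon>0$ such that, for all sufficiently large $w$ divisible by a fixed integer and all $0\le l\le w$, some such form has $\operatorname{ord}\phi\ge\varepsilon\,w\,(l+1)$.*

*Proof.* (a) Fix one choice of $\theta_1,\dots,\theta_g$, with $y_j$ and $\Pi$ as above. Write $\phi=\Phi(\tau,0)$, and express each $\xi_j$ in terms of $y_j$. Then
$$P=\Pi^{k_0l}\,G^{gk_0l}\,\Phi^{k_0}$$
is a polynomial in the $y_j$ of degree at most $gk_0l$. Its coefficients are holomorphic modular forms of weight $k_0L$, where $L=O(w)$.

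Set $d=gk_0l+1$. After multiplying $P$ by a power of $G$, we may assume that $L\ge d$, still with $L=O(w)$. Now $P(f)$ is a nonzero multiple of $\phi$ in the local ring of $S^*$ at $\infty$. By Propositions 4.3 and 3.1,
$$\operatorname{ord}_{\mathfrak m}\phi\le\operatorname{ord}_{\mathfrak m}P(f)=O(Ld)=O(w(l+1)).$$

It remains to compare the two notions of order. Take a toroidal resolution of the cusp. It has finitely many exceptional divisors $B_i$, corresponding to totally positive elements $\beta_i\in F$. The order of $\phi$ along $B_i$ is
$$\min\{\operatorname{Tr}(\nu\beta_i)\mid a_\nu\ne0\}\ge\varepsilon_1\operatorname{ord}\phi,$$
for a fixed $\varepsilon_1>0$. The pullback of $\mathfrak m$ contains $\mathcal O(-a\sum B_i)$ for a fixed $a$. Hence $\phi$ is integral over $\mathfrak m^t$, where $t=\lfloor\varepsilon_1\operatorname{ord}\phi/a\rfloor$.

By Rees's theorem for analytically unramified local rings [10, Section 9.2], there is a fixed $t_0$ such that $\overline{\mathfrak m^t}\subseteq\mathfrak m^{t-t_0}$ for all $t\geq t_0$. Thus $\operatorname{ord}\phi=O(\operatorname{ord}_{\mathfrak m}\phi+1)$, which proves (a).

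(b) We keep the given group here. The construction of $G$ and the $y_j$ can be carried out for it on a nonempty open set, which is all that is needed. The map $\Phi\mapsto\Phi(\tau,0)$ is injective. Indeed, if $\Phi(\tau,0)=0$, then $\Phi$ vanishes on all the leaves with $\lambda\in\Gamma\infty$, and this orbit is Zariski dense in $(\mathbb P^1)^g$.

Let $k_0$ divide $w$, and suppose first that $l\le w/(2k_0(b+1)g)$. Consider the functions
$$\psi\,G^{(b+1)gl}\,y_1^{\alpha_1}\cdots y_g^{\alpha_g}\qquad(0\le\alpha_j\le l),$$
where $\psi$ is a modular form of weight $w-k_0(b+1)gl\ge w/2$. They are holomorphic, of weight $w$ and depth at most $l$. For large $w$, they span a space of dimension at least $\varepsilon_2w^g(l+1)^g$, for a fixed $\varepsilon_2>0$.

Only $O(T^g+1)$ exponents $\nu$ have trace less than $T$. So this space contains a form of the required order. For larger $l$, apply this to the greatest admissible depth, which is comparable to $w$. ∎

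To carry Nesterenko's transcendence method over to Hilbert modular forms, one would also need to allow exponentials as arguments and to mix different weights. Our proof does not cover this, since those functions are not invariant under the units fixing the cusp, and so do not define germs on $S^*$. The count of parameters suggests the following.

**Question 4.5.** *Fix finitely many Hilbert modular forms, finitely many of their partial derivatives, and finitely many exponentials $e^{2\pi i\operatorname{Tr}(\nu\tau)}$ with $\nu$ totally positive. Does every nonzero function given by a polynomial of degree $d$ in these have order $O(d^4)$?*
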